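\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Ambidexterity, Hopf Elements, and the Telescope Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the telescope conjecture holds, at every height, for modules over any $\mathbb E_\infty$-ring in which the first Hopf element $\alpha_1$ vanishes. The reason is that ambidexterity produces complex orientations: in any $p$-local stable $1$-semiadditive presentably symmetric monoidal $\infty$-category, a commutative algebra with $\alpha_1=0$ is complex orientable. Consequently, attaching one $\mathbb E_\infty$-cell to the $T(n)$-local sphere yields an even $K(n)$-local ring, and $K(n)$-localization is the completion of $T(n)$-localization along this ring. The same completion turns the universal higher semiadditive $\infty$-category of height $n$ into $\Sp_{K(n)}$. This describes $\Sp_{K(n)}$ without reference to formal groups or periodic self maps.
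\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Results}

A polynomial is determined up to a scalar by its roots, so $\CP^m$ is the quotient of $(\CP^1)^m$ by the symmetric group $\Sigma_m$. The space $(\CP^1)^m$ is stably a wedge of spheres, and the quotient map has degree $m!$. Hence, if one can divide by the orders of finite groups, the top cell of $\CP^m$ splits off. This is one way to see that rational ring spectra are complex orientable. Locally at a prime $p$, the splitting first fails for $m=p$. The obstruction is the Hopf element
\[
\alpha_1\in\pi_{2p-3}\bS,
\]
which is $\eta$ when $p=2$, and it is followed by infinitely many further obstructions.

There are, however, $p$-local settings in which one can divide by the order of a group in a derived sense. Let $T(n)$ be the telescope of a $v_n$-self map on a finite spectrum of type $n$, and let $K(n)$ be Morava $K$-theory.

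\begin{thm}[Kuhn \cite{Kuhn}, Carmeli--Schlank--Yanovski \cite{CSY}]\label{thm:CSY}
The $\infty$-category $\Sp_{T(n)}$ is $1$-semiadditive, and in fact $\infty$-semiadditive.
\end{thm}

The corresponding result for the subcategory $\Sp_{K(n)}\subseteq\Sp_{T(n)}$ is due to Hopkins and Lurie \cite{HL}. Ravenel's telescope conjecture predicted that this inclusion is an equality.

\begin{thm}[Burklund--Hahn--Levy--Schlank \cite{BHLS}]
For every prime $p$ and every $n\ge2$, the inclusion $\Sp_{K(n)}\subseteq\Sp_{T(n)}$ is strict.
\end{thm}

The two localizations do agree on modules over complex cobordism. So the difference between them disappears once all of the obstructions above are killed. Our first result says that, for commutative rings, it is enough to kill the first one.

\begin{theorem}[\ref{thm:telescope}]\label{A}
Let $R$ be a $p$-local $\mathbb E_\infty$-ring.
\begin{enumerate}
\item If $\alpha_1=0$ in $\pi_*L_{T(n)}R$, then $L_{T(n)}R$ is complex orientable, and every $T(n)$-local $R$-module is $K(n)$-local.
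\item If $\alpha_1=0$ in $\pi_*R$, then $L_n^fM\simeq L_nM$ for every $R$-module $M$ and every $n\ge0$.
\end{enumerate}
\end{theorem}

In particular, $\alpha_1$ is non-zero in every $T(n)$-local $\mathbb E_\infty$-ring that is not $K(n)$-local. The universal ring to which Theorem~\ref{A} applies is
\[
Q=\bS/\!\!/\alpha_1,
\]
obtained from the $p$-local sphere by attaching one $\mathbb E_\infty$-cell along $\alpha_1$. This ring is not complex orientable (Remark~\ref{rem:Q}). Nevertheless, it accounts exactly for the difference between $T(n)$ and $K(n)$.

\begin{theorem}[\ref{thm:completion}, \ref{prop:even}]\label{B}
Let $n\ge1$.
\begin{enumerate}
\item The spectra $T(n)\otimes Q$ and $K(n)$ are Bousfield equivalent.
\item $\Sp_{K(n)}$ is the thick subcategory of $\Sp_{T(n)}$ generated by the $T(n)$-local $Q$-modules.
\item For every spectrum $X$, we have $L_{K(n)}X\simeq\Tot\, L_{T(n)}(Q^{\otimes\bullet+1}\otimes X)$.
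\item The homotopy groups of $L_{T(n)}Q$ are concentrated in even degrees.
\end{enumerate}
\end{theorem}

Thus, killing $\alpha_1$ in the $T(n)$-local sphere, as a commutative ring, kills all the classes of odd degree and all the classes that $K(n)$-localization fails to detect.

Both theorems rest on a construction of complex orientations which uses nothing about $\Sp_{T(n)}$ except $1$-semiadditivity. By a \emph{tensor category} we shall mean a $p$-local, stable, presentably symmetric monoidal $\infty$-category.

\begin{theorem}[\ref{thm:orientation}]\label{C}
A commutative algebra $R$ in a $1$-semiadditive tensor category is complex orientable if and only if $\alpha_1=0$ in $\pi_*R$.
\end{theorem}

This generality lets us address the question of how much of chromatic homotopy theory is forced by higher semiadditivity. It was conjectured in \cite[Conjecture 1.1.5]{CSY} that presentable stable $1$-semiadditive $\infty$-categories are $\infty$-semiadditive. Let $\Z$ be the universal $p$-local such $\infty$-category, and let $\Z_n$ be the universal $\infty$-semiadditive one of semiadditive height $n$ \cite{Height}. The original hope that $\Z_n\simeq\Sp_{T(n)}$ was refuted by Yuan \cite{Yuan}, who lifted the $p$-complete sphere to a commutative algebra in $\Z_1$. In Yuan's example $\alpha_1\ne0$, and this turns out to be unavoidable.

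\begin{theorem}[\ref{thm:structure}]\label{D}
Let $R$ be a $p$-local $\mathbb E_\infty$-ring in which $\alpha_1=0$. Then
\[
\Mod_R(\Z)\simeq\prod_{n\ge0}\Mod_R(\Sp_{K(n)}).
\]
Hence every presentable $R$-linear $1$-semiadditive $\infty$-category is $\infty$-semiadditive, and is a product of $K(n)$-local $\infty$-categories.
\end{theorem}

Descending along $Q$, we recover the $K(n)$-local $\infty$-categories themselves.

\begin{theorem}[\ref{cor:universal}]\label{E}
The $\infty$-category $\Sp_{K(n)}$ is the Bousfield localization of $\Z_n$ with respect to $Q$. Moreover,
\[
\Tot\,\Mod_{Q^{\otimes\bullet+1}}(\Z)\simeq\prod_{n\ge0}\Sp_{K(n)}.
\]
\end{theorem}

The left-hand side is defined using only finite groups, stability, and one Hopf element. The formal groups, and the partition by height, appear in the answer.

We emphasize what is not proved here. Our results do not settle \cite[Conjecture 1.1.5]{CSY} when $\alpha_1\ne0$. In particular, we do not decide whether every $1$-semiadditive localization of spectra is $\infty$-semiadditive. We only determine such localizations on $Q$-modules (Corollary~\ref{cor:localizations}).

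\subsection{Background and Related Work}

An $\infty$-category is \emph{$1$-semiadditive} if it is semiadditive and, for each finite group $G$ and each object $X$ with a $G$-action, the norm $X_{hG}\to X^{hG}$ is an isomorphism. We use this through one consequence: transfer maps admit sections. That reformulation of Tate vanishing goes back to Kuhn \cite{Kuhn} and Clausen--Mathew \cite{CM}. It also underlies the use of Morava $K$-theory for Poincar\'e duality on orbifolds, as in \cite{AB}. One can view the proof of Theorem~\ref{C} as pushing the fundamental class of the orbifold $[(\CP^1)^m/\Sigma_m]$ forward to its coarse space. The related fact that $\CP^\infty$ is the free strictly commutative group on $S^2$ is the starting point of \cite{GN}.

Theorem~\ref{C} is an analogue of Steinberger's theorem that an $H_\infty$-ring with $p=0$ is a generalized Eilenberg--MacLane spectrum \cite[Chapter III]{BMMS}. Obtaining Thom classes from power operations is also classical, and is the content of the $H_\infty^d$-structures of \cite{BMMS}. Baker \cite{Baker} used power operations to study $Q$ and its relation to $BP$.

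In the telescopic setting, the closest earlier result is the chromatic Nullstellensatz of Burklund--Schlank--Yuan \cite{BSY}. It implies that every non-zero $T(n)$-local $\mathbb E_\infty$-ring \emph{maps to} a non-zero complex orientable one, built by a transfinite process. By Theorem~\ref{A}, a single cell suffices.

Theorem~\ref{B} should be compared with the cyclotomic completion of \cite{Fourier}, a localization that lies between $\Sp_{K(n)}$ and $\Sp_{T(n)}$. Theorem~\ref{E} should be compared with a conjecture of Schlank, recorded in \cite{Myers}, which seeks to characterize $\Sp_{T(n)}$ inside $\Z_n$ by means of the $p$-th cyclotomic extension. In both of our statements, $Q$ takes the place of a cyclotomic extension.

\subsection{Outline of the Proof}

We sketch Theorem~\ref{C} for $R=\one$. It suffices to show that
\begin{quotation}
(1) For every $m$, the top cell of $\CP^m$ splits off after tensoring with $\one$.
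\end{quotation}
Let $G\subseteq\Sigma_m$ be a Sylow $p$-subgroup, and let $V=\mathbb C^m$ be its permutation representation. The quotient map $(\CP^1)^m\to\CP^m$ gives a stable map $(S^V)_{hG}\to\Sigma^\infty_+\CP^m$. Its projection to the top cell is a unit multiple of the transfer, because $\Sigma_m$ acts freely on a generic fiber. By $1$-semiadditivity, this transfer has a section provided that
\begin{quotation}
(2) The action of $G$ on $S^V\otimes\one$ is trivial.
\end{quotation}
Since $G$ is built from $C_p$ by products and wreath products, equivariant tensor powers reduce us to
\begin{quotation}
(3) The action of $C_p$ on $S^{\mathbb C^p}\otimes\one$ is trivial.
\end{quotation}
If $\alpha_1=0$, there is an orientation class $x$ on $\CP^p$. The top coefficient of its total $p$-th power is the required trivialization.

For Theorem~\ref{D}, the main point is to exclude objects of infinite height. At infinite height, we show that a section of the transfer for $C_p$ would make it possible to sum arbitrary infinite series. This contradicts the interchange of the order of summation.

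\subsection{Organization}

In section 2 we discuss transfers, and prove (3) and (2). In section 3 we compute the top cell of the quotient map and prove Theorem~\ref{C}. In section 4 we deduce Theorems~\ref{A} and~\ref{B}. In section 5 we prove Theorems~\ref{D} and~\ref{E}.

\subsection{Terminology and Notation}

\begin{enumerate}
\item All spectra, including $\bS$ and $MU$, are localized at a fixed prime $p$. We write $F(n)$ for a finite spectrum of type $n$, and $I_n=(p,v_1,\dots,v_{n-1})\subseteq\pi_*MU$.
\item A tensor category $\C$ is tensored over spectra. We write $\one[A]=\Sigma^\infty_+A\otimes\one$ for a space $A$, and $\pi_*X=\pi_*\hom(\one,X)$.
\item If $\C\to\mathcal D$ is a colimit preserving symmetric monoidal functor of tensor categories and $\C$ is $1$-semiadditive, then so is $\mathcal D$ \cite[Corollary 3.3.2]{CSY}. We use this without comment.
\item A commutative algebra $R\in\C$ is \emph{complex orientable} if its unit extends to a map $\Sigma^{\infty-2}\CP^\infty\otimes\one\to R$. Such an extension gives a map of homotopy rings $MU\to\hom(\one,R)$.
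\item $Q$ is the pushout of $\mathbb E_\infty$-rings $\bS\leftarrow\Sym(S^{2p-3})\to\bS$ along $\alpha_1$ and $0$. An $\mathbb E_\infty$-ring receives a map from $Q$ if and only if $\alpha_1$ vanishes in it.
\item Group actions are Borel actions, that is, local systems on $BG$. A local system is \emph{constant} if it is isomorphic to one pulled back from a point.
\end{enumerate}

\section{Transfers and Oriented Representations}

\subsection{Transfers}

Let $G$ be a finite group, let $e\colon\mathrm{pt}\to BG$ be the base point, and let $\C$ be a tensor category. The left and right adjoints $e_!$ and $e_*$ of $e^*$ agree, since finite sums and products agree in $\C$.

\begin{defn}
For $X\in\C^{BG}$, let $c_X\colon X\to e_*e^*X\simeq e_!e^*X$ be the unit map. The \emph{transfer} is the induced map on homotopy orbits
\[
\tr_X\colon X_{hG}\to(e_!e^*X)_{hG}\simeq e^*X.
\]
\end{defn}

Transfers are preserved by colimit preserving functors, in particular by $-\otimes\one\colon\Sp\to\C$.

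\begin{lem}\label{lem:section}
If $\C$ is $1$-semiadditive and $X\in\C^{BG}$ is constant, then $\tr_X$ has a section.
\end{lem}

\begin{proof}
Naturality of the norm gives a commutative square whose vertical maps are isomorphisms:
\[
\xymatrix{X_{hG}\ar[r]^-{c_X}\ar[d]&(e_*e^*X)_{hG}\ar[d]\\ X^{hG}\ar[r]^-{c_X}&(e_*e^*X)^{hG}.}
\]
The bottom map is evaluation at the base point, $X^{hG}\to e^*X$. For constant $X$, the diagonal is a section of it.
\end{proof}

\subsection{Orientations from Equivariant Powers}

Semiadditivity of higher order plays no role in this subsection.

\begin{defn}
A complex representation $V$ of $G$ is \emph{$\C$-orientable} if the local system $S^V\otimes\one\in\C^{BG}$ is constant.
\end{defn}

\begin{lem}\label{lem:CPp}
Suppose that $\alpha_1=0$ in $\pi_*\one$, and put $K=\Sigma^\infty\CP^p\otimes\one$. There are maps
\[
x\colon K\to\Sigma^2\one,\qquad b\colon\Sigma^{2p}\one\to K,
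\]
such that $x^p\circ b$ is the identity. Here $x^k$ denotes the reduced diagonal $K\to K^{\otimes k}$ followed by $x^{\otimes k}$.
\end{lem}

\begin{proof}
We have $\pi_j\bS=0$ for $0<j<2p-3$, so $\Sigma^\infty\CP^{p-1}$ is a sum of spheres. Project it onto the bottom cell $S^2$. The obstruction to extending this projection over $\CP^p$ lies in $\pi_{2p-3}\bS$, which is generated by $\alpha_1$. It therefore vanishes after tensoring with $\one$, and we obtain a map $x$ that is the identity on the bottom cell.

For $k\le p$, the reduced diagonal $\CP^k\to(\CP^p)^{\wedge k}$ deforms into the $2k$-skeleton $S^{2k}$ of the target. The resulting map $\CP^k\to S^{2k}$ has degree one, by the ring structure of $H^*(\CP^k;\mathbb Z)$. So the restriction of $x^k$ to $\CP^k$ is the projection to the top cell. By induction on the skeleta,
\[
(x,x^2,\dots,x^p)\colon K\to\Sigma^2\one\oplus\Sigma^4\one\oplus\dots\oplus\Sigma^{2p}\one
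\]
is an isomorphism. Let $b$ be the restriction of its inverse to the last summand.
\end{proof}

\begin{prop}\label{prop:Cp}
If $\alpha_1=0$ in $\pi_*\one$, then the regular representation $\mathbb C^p$ of $C_p$ is $\C$-orientable.
\end{prop}

\begin{proof}
Give $K$ and $\Sigma^{2p}\one$ the trivial action, and let $C_p$ act on $p$-th tensor powers by permuting the factors. All three maps in the composition
\[
\Sigma^{2p}\one\xrightarrow{\ b\ }K\xrightarrow{\ \Delta\ }K^{\otimes p}\xrightarrow{x^{\otimes p}}(\Sigma^2\one)^{\otimes p}\simeq S^{\mathbb C^p}\otimes\one
\]
are then maps of local systems on $BC_p$. The underlying map of the composition is $x^p\circ b$, which is an isomorphism. So the composition is an isomorphism of local systems, and its source is constant.
\end{proof}

\begin{prop}\label{prop:Sylow}
Suppose that $\alpha_1=0$ in $\pi_*\one$, and let $G\subseteq\Sigma_m$ be a Sylow $p$-subgroup. Then the permutation representation $\mathbb C^m$ of $G$ is $\C$-orientable.
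\end{prop}

\begin{proof}
The group $G$ is a product of iterated wreath products $C_p\wr\dots\wr C_p$, and $\mathbb C^m$ is the external sum of their permutation representations. Orientability is preserved by external sums. It therefore suffices to show that if a $d$-dimensional representation $V$ of $W$ is orientable, then so is the representation $V^{\oplus p}$ of $W\wr C_p$.

Apply the equivariant power functor $\C^{BW}\to\C^{B(W\wr C_p)}$ of \cite[Section 3.4]{CSY} to an isomorphism $S^V\otimes\one\simeq\Sigma^{2d}\one$. We get an isomorphism
\[
S^{V^{\oplus p}}\otimes\one\simeq(\Sigma^{2d}\one)^{\otimes p}\simeq(S^{\mathbb C^p}\otimes\one)^{\otimes d},
\]
where $W\wr C_p$ acts on the right-hand side through $C_p$. That local system is constant by Proposition~\ref{prop:Cp}.
\end{proof}

\section{Symmetric Powers and Complex Orientations}

\subsection{The Top Cell of Projective Space}

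The next statement concerns ordinary spectra. Let $\kappa\colon\Sigma^\infty_+\CP^m\to S^{2m}$ be the projection to the top cell.

\begin{prop}\label{prop:topcell}
Let $G\subseteq\Sigma_m$ be a subgroup of index $r$, and let $V=\mathbb C^m$ be its permutation representation. There is a map of spectra
\[
\sigma\colon(S^V)_{hG}\to\Sigma^\infty_+\CP^m
\]
such that $\kappa\circ\sigma\simeq r\cdot\tr_{S^V}$.
\end{prop}

\begin{proof}
Identify $\CP^m$ with the space of effective divisors of degree $m$ on $\CP^1=\mathbb C\cup\{\infty\}$. The divisors that contain $\infty$ form a hyperplane $\CP^{m-1}$. Its preimage under the quotient map $q\colon(\CP^1)^m\to\CP^m$ consists of the tuples with some coordinate equal to $\infty$. Collapsing these subspaces gives a commutative square of pointed $G$-spaces
\[
\xymatrix{(\CP^1)^m_+\ar[r]^-{q}\ar[d]&\CP^m_+\ar[d]^{\kappa}\\ S^V\ar[r]^-{\bar q}&S^{2m},}
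\]
in which $G$ acts trivially on the right column. The map $\bar q$ is the one-point compactification of the map that sends $(z_1,\dots,z_m)$ to the monic polynomial with these roots.

The left vertical map is the $m$-th smash power of $\CP^1_+\to S^2$. The latter has a stable section, whose $m$-th tensor power is an equivariant stable section of the former. Composing this section with $q$ gives an equivariant map $S^V\to\Sigma^\infty_+\CP^m$ that lifts $\bar q$. Let $\sigma$ be its adjoint. It remains to identify the adjoint $(S^V)_{hG}\to S^{2m}$ of $\bar q$.

Choose a small open ball $D$ of polynomials with distinct roots, and identify $S^{2m}$ with the one-point compactification $D^+$ by the collapse map. The preimage $\bar q^{-1}(D)$ consists of $m!$ sheets, which $\Sigma_m$ permutes simply transitively. Each sheet maps biholomorphically onto $D$. The sheets fall into $r$ free $G$-orbits. Collapsing onto the $i$-th orbit, and identifying each of its sheets with $D$ via $\bar q$, gives an equivariant map
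\[
u_i\colon S^V\to G_+\wedge D^+,
\]
where $G$ acts only on the first factor of the target. Stably we have $\bar q=\sum_{i=1}^r\nabla u_i$, where $\nabla\colon G_+\wedge D^+\to D^+$ is the fold map.

As a local system of spectra, $G_+\wedge D^+$ is $e_*D^+$. By adjunction, $u_i$ is determined by its projection $S^V\to D^+$ onto the summand of the identity element. This projection has degree one, because holomorphic maps preserve orientation. Hence $u_i$ is the unit map $c_{S^V}$, under the degree one identification $D^+\simeq e^*S^V$. Finally, $\nabla$ is adjoint to the canonical isomorphism $(e_!D^+)_{hG}\simeq D^+$. So each $\nabla u_i$ is adjoint to $\tr_{S^V}$.
\end{proof}

For $m=2$, this recovers the classical fact that $\eta$ extends to a stable map $\mathbb{RP}^\infty\to S^0$.

\subsection{The Orientation Theorem}

\begin{thm}\label{thm:orientation}
Let $R$ be a commutative algebra in a $1$-semiadditive tensor category $\C$. Then $R$ is complex orientable if and only if $\alpha_1=0$ in $\pi_*R$.
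\end{thm}

\begin{proof}
The condition is necessary because $\pi_{2p-3}MU=0$. For the converse, we replace $\C$ by $\Mod_R(\C)$ and assume that $R=\one$.

Fix $m\ge2$, let $G\subseteq\Sigma_m$ be a Sylow $p$-subgroup, and let $V=\mathbb C^m$. By Proposition~\ref{prop:topcell}, the composition
\[
(S^V\otimes\one)_{hG}\xrightarrow{\ \sigma\ }\one[\CP^m]\xrightarrow{\ \kappa\ }\Sigma^{2m}\one
\]
is $[\Sigma_m:G]$ times the transfer of $S^V\otimes\one$. The index is a $p$-local unit. The local system $S^V\otimes\one$ is constant by Proposition~\ref{prop:Sylow}, so its transfer has a section by Lemma~\ref{lem:section}. Hence $\kappa$ has a section in $\C$. Equivalently, the map $\one[\CP^{m-1}]\to\one[\CP^m]$ has a retraction.

The projection $\one[\CP^1]\to\Sigma^2\one$ therefore extends successively over every $\one[\CP^m]$, and so over their colimit $\one[\CP^\infty]$. This extension is a complex orientation.
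\end{proof}

\begin{rem}\label{rem:Q}
The assumption of $1$-semiadditivity cannot be dropped, since $Q$ is not complex orientable. Indeed, $H\mathbb Z\otimes Q\simeq H\mathbb Z\otimes\Sym(S^{2p-2})$, so that
\[
H_{2p^2-2}(Q;\mathbb Z_{(p)})\cong\bigoplus_{k}H_{(p+1-k)(2p-2)}(B\Sigma_k;\mathbb Z_{(p)})\cong\mathbb Z_{(p)}.
\]
On the other hand, the image of $H_{2p^2-2}(MU;\mathbb Z_{(p)})$ in the dual Steenrod algebra is $2$-dimensional. So the Thom class $MU\to H\mathbb F_p$ does not factor through $Q$, as it would if $Q$ were complex orientable.
\end{rem}

\section{Applications to Telescopic Localization}

\subsection{The Telescope Conjecture}

We recall some standard facts, for which see \cite{Rav92,Hovey,HS}. Let $L_n^f$ and $L_n$ be the localizations with respect to $T(0)\oplus\dots\oplus T(n)$ and $K(0)\oplus\dots\oplus K(n)$ respectively. Both are smashing. The fiber $A_n$ of $L_n^f\bS\to L_n\bS$ satisfies
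\[
A_n\otimes MU=0.
\]
A $T(n)$-local spectrum is both $L_n^f$-local and $F(n)$-local. A spectrum is $K(n)$-local if and only if it is both $L_n$-local and $F(n)$-local.

\begin{thm}\label{thm:telescope}
Let $R$ be an $\mathbb E_\infty$-ring.
\begin{enumerate}
\item If $\alpha_1=0$ in $\pi_*L_{T(n)}R$, then $L_{T(n)}R$ is complex orientable, and every $T(n)$-local $R$-module is $K(n)$-local.
\item If $\alpha_1=0$ in $\pi_*R$, then $L_n^fM\to L_nM$ is an isomorphism for every $R$-module $M$ and every $n\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), put $B=L_{T(n)}R$. By Theorems~\ref{thm:CSY} and~\ref{thm:orientation}, $B$ is complex orientable. It is therefore a retract of $MU\otimes B$, and so $A_j\otimes B=0$ for every $j$. A $T(n)$-local $R$-module $M$ is a $B$-module, so $A_n\otimes M=0$. Thus $M\simeq L_n^fM\simeq L_nM$. As $M$ is also $F(n)$-local, it is $K(n)$-local.

For (2), it suffices to show that $A_n\otimes R=0$. This spectrum is $L_n^f$-local, so it suffices to show that it is $T(k)$-acyclic for all $k\le n$. By the proof of (1),
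\[
T(k)\otimes A_n\otimes R\simeq T(k)\otimes A_n\otimes L_{T(k)}R=0.\qedhere
\]
\end{proof}

\subsection{$K(n)$-Localization as a Completion}

Let $n\ge1$, and let $E_n$ be Morava $E$-theory. Since $E_n$ is even, it receives an $\mathbb E_\infty$-map from $Q$. In particular, $K(n)_*Q\ne0$.

A commutative algebra is \emph{descendable} if the thick tensor ideal that it generates contains the unit. By a theorem of Hopkins and Ravenel, $E_n$ is descendable in $\Sp_{K(n)}$ \cite[Proposition 10.10]{Mathew}. Hence so is $L_{K(n)}Q$. By \cite[Section 3.3]{Mathew}, it follows that
\begin{equation}\label{eq:descent}
L_{K(n)}X\simeq\Tot\,L_{K(n)}(Q^{\otimes\bullet+1}\otimes X),\qquad
\Sp_{K(n)}\simeq\Tot\,\Mod_{Q^{\otimes\bullet+1}}(\Sp_{K(n)}).
\end{equation}
These equivalences also hold for $n=0$, where $\mathbb Q\to\mathbb Q\otimes Q$ admits a retraction.

\begin{thm}\label{thm:completion}
Let $n\ge1$ and let $X$ be a spectrum.
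\begin{enumerate}
\item $K(n)\otimes X=0$ if and only if $T(n)\otimes Q\otimes X=0$.
\item $\Sp_{K(n)}$ is the thick subcategory of $\Sp_{T(n)}$ generated by the $T(n)$-local $Q$-modules.
\item $L_{K(n)}X\simeq\Tot\,L_{T(n)}(Q^{\otimes\bullet+1}\otimes X)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:telescope}, we have $L_{T(n)}M\simeq L_{K(n)}M$ for every $Q$-module $M$. Taking $M=Q\otimes X$, part (1) follows from the K\"unneth formula and $K(n)_*Q\ne0$. For (2), the $T(n)$-local $Q$-modules lie in the thick subcategory $\Sp_{K(n)}$, and they generate it by descendability. Part (3) is the first equivalence in \eqref{eq:descent}.
\end{proof}

\begin{prop}\label{prop:even}
For $n\ge1$, the homotopy groups of $L_{T(n)}Q$ are concentrated in even degrees.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:telescope}, $L_{T(n)}Q$ is complex orientable and $K(n)$-local. It is therefore a retract of $L_{K(n)}(MU\otimes Q)$. As $\alpha_1$ vanishes in $MU$, we have $MU\otimes Q\simeq MU\otimes Y$, where $Y=\Sym(S^{2p-2})$.

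The spectrum $Y$ is a sum of Thom spectra of complex vector bundles over the spaces $B\Sigma_k$. These spaces have even Morava $K$-theory \cite[Section 7]{HKR}, so $K(n)_*Y$ is even. By \cite{JW}, the spectrum $v_n^{-1}MU/I_n\otimes Y$ is then even as well. It follows by induction that the spectra
\[
v_n^{-1}MU/(p^a,v_1^a,\dots,v_{n-1}^a)\otimes Y,\qquad a\ge1,
\]
are even, and that the maps between them are surjective on homotopy groups. Their limit is $L_{K(n)}(MU\otimes Y)$, which is therefore even.
\end{proof}

\section{Applications to Higher Semiadditivity}

\subsection{Excluding Infinite Height}

We begin with a form of the Eilenberg swindle. Let $N=\bigoplus_{i\ge0}\one$, and let $\mathrm{pr}_i\colon N\to\one$ be the projections.

\begin{lem}\label{lem:swindle}
Let $\C$ be a tensor category. If there is a map $h\colon\one\to N$ with $\mathrm{pr}_i\circ h=1$ for all $i\ge0$, then $\C=0$.
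\end{lem}

\begin{proof}
A map out of a direct sum is determined up to homotopy by its restrictions to the summands. Let $B\colon N\otimes N\to\one$ be the map whose $(i,j)$-th entry is $1$ if $j=i$, is $-1$ if $j=i+1$, and is $0$ otherwise.

The $i$-th entry of $B\circ(\mathrm{id}\otimes h)\colon N\to\one$ is $(\mathrm{pr}_i-\mathrm{pr}_{i+1})\circ h=0$, so this map is zero. The $j$-th entry of $B\circ(h\otimes\mathrm{id})$ is $(\mathrm{pr}_j-\mathrm{pr}_{j-1})\circ h=0$ for $j>0$, and is $1$ for $j=0$. So this map is $\mathrm{pr}_0$. Computing $B\circ(h\otimes h)$ in the two orders gives $0=1$ in $\pi_0\one$.
\end{proof}

Following \cite{Height}, an object $X$ has \emph{finite stable height} if $F\otimes X=0$ for some non-zero finite spectrum $F$.

\begin{prop}\label{prop:infinite}
Let $\C$ be a $1$-semiadditive tensor category with $\alpha_1=0$ in $\pi_*\one$. If $\C$ has no non-zero object of finite stable height, then $\C=0$.
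\end{prop}

\begin{proof}
Put $R=\hom(\one,\one)$. By Theorem~\ref{thm:orientation}, there is a map of homotopy rings $MU\to R$. Let $\tau\in R^0(BC_p)$ be the class of the transfer $\one[BC_p]\to\one$. By Lemma~\ref{lem:section}, the transfer has a section $s$. Composition with $s$ is a $\pi_*R$-linear map
\[
\textstyle\int\colon R^*(BC_p)\to\pi_{-*}R,\qquad\text{with }\int\tau=1.
\]
By Quillen's formula \cite[Proposition 4.2]{Quillen}, $\tau$ is the image of the power series
\[
[p](x)/x=\sum_{k\ge0}c_kx^k\ \in\ MU^0(\CP^\infty).
\]
For $j\ge0$, let $\tau_j\in R^0(BC_p)$ be the image of the tail $\sum_{k\ge j}c_kx^k$. Then
\[
\textstyle\int\tau_j=1-y_j,\qquad y_j=\sum_{k<j}c_k\int x^k.
\]

We claim that $1-y_j$ is a unit. Choose $n$ with $p^n>j$, so that $c_k\in I_n$ for all $k<j$. Let $F$ be a finite ring spectrum of type $n$, for example $F(n)\otimes DF(n)$. By the Landweber filtration theorem, a power of $I_n$ annihilates $MU_*F$. So a power of $y_j$ maps to zero in $\pi_0(R\otimes F)$, and $y_j$ acts nilpotently on $F\otimes\one$. The cofiber of $1-y_j\colon\one\to\one$ is therefore killed by $F$. By assumption it vanishes, which proves the claim.

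Put $\phi_j=(1-y_j)^{-1}\tau_j$, so that $\int\phi_j=1$. Since $\phi_j$ is a multiple of $x^j$, it vanishes on the $(2j-1)$-skeleton of $BC_p$. Let $P_j$ be the quotient of $\Sigma^\infty_+BC_p$ by this skeleton, and choose a factorization $\tilde\phi_j\colon P_j\otimes\one\to\one$ of $\phi_j$.

The spectrum $P_j$ is $2j$-connective, so $\bigoplus_jP_j\to\prod_jP_j$ is an isomorphism of spectra. The quotient maps thus assemble to a map $\Sigma^\infty_+BC_p\to\bigoplus_jP_j$. Consider the composition
\[
h\colon\one\xrightarrow{\ s\ }\one[BC_p]\longrightarrow\bigoplus_jP_j\otimes\one\xrightarrow{\ \oplus\tilde\phi_j\ }\bigoplus_j\one.
\]
We have $\mathrm{pr}_j\circ h=\int\phi_j=1$ for every $j$. Hence $\C=0$ by Lemma~\ref{lem:swindle}.
\end{proof}

\subsection{The Chromatic Decomposition}

Tensor products of presentable $\infty$-categories are taken in $\mathrm{Pr}^L$. The $\infty$-category $\Z$ of $1$-commutative monoids in $p$-local spectra is an idempotent algebra there. Its modules are the presentable, stable, $p$-local, $1$-semiadditive $\infty$-categories. For such a $\C$, let $\C_\infty$ be the right orthogonal of the objects of finite stable height. We need the following results.

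\begin{thm}[Carmeli--Schlank--Yanovski \cite{Height}]\label{thm:height}
Let $\C$ be a $\Z$-module.
\begin{enumerate}
\item \emph{(Theorem E.)} If $\C_\infty=0$, then $\C$ is $\infty$-semiadditive and $\C\simeq\prod_{n\ge0}\C_n$, where $\C_n$ consists of the objects of semiadditive height $n$.
\item \emph{(Theorem F and Corollary 5.5.14.)} There is an idempotent algebra $\Z_n$ whose modules are the presentable, stable, $p$-local, $\infty$-semiadditive $\infty$-categories of height $n$. The $\infty$-category $\Sp_{T(n)}$ is a smashing localization of $\Z_n$.
\item \emph{(Theorem G.)} $\Z\otimes L_m^f\Sp\simeq\prod_{k=0}^m\Sp_{T(k)}$.
\end{enumerate}
\end{thm}

A non-zero object cannot have two different semiadditive heights. It follows that $\Z_n\otimes\Sp_{T(k)}=0$ for $k\ne n$.

\begin{thm}\label{thm:structure}
Let $R$ be an $\mathbb E_\infty$-ring in which $\alpha_1=0$. The canonical symmetric monoidal functor
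\[
\Mod_R(\Z)\to\prod_{n\ge0}\Mod_R(\Sp_{K(n)})
\]
is an equivalence. Consequently, every presentable $R$-linear $1$-semiadditive $\infty$-category is $\infty$-semiadditive, and is a product over $n\ge0$ of $\Sp_{K(n)}$-modules.
\end{thm}

\begin{proof}
Put $\C=\Mod_R(\Z)\simeq\Mod_R\otimes\Z$. By the thick subcategory theorem, the objects of finite stable height are those of the form $L_m^f\bS\otimes X$ for some $m$. So $\C_\infty$ is the quotient of $\C$ by the localizing tensor ideal generated by the objects $L_m^f\bS\otimes\one$. It is therefore a $1$-semiadditive tensor category in which $\alpha_1=0$. An object of $\C_\infty$ of finite stable height is orthogonal to itself, and hence is zero. By Proposition~\ref{prop:infinite}, we get $\C_\infty=0$. By Theorem~\ref{thm:height}(1), $\C$ is $\infty$-semiadditive and $\C\simeq\prod_n\C_n$.

We now identify $\C_n$. We have $\C_n\otimes\Sp_{T(k)}=0$ for $k\ne n$, so Theorem~\ref{thm:height}(3) gives
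\[
\C_n\otimes L_m^f\Sp\simeq\C_n\otimes\Sp_{T(n)}\qquad\text{for all }m\ge n.
\]
The left-hand side is the full subcategory of objects of $\C_n$ that are killed by $F(m+1)$. As it is independent of $m\ge n$, it contains every object of $\C_n$ of finite stable height. It is presentable and closed under colimits, and its right orthogonal vanishes, so it is all of $\C_n$. Hence
\[
\C_n\simeq\C_n\otimes\Sp_{T(n)}\simeq\C\otimes\Sp_{T(n)}\simeq\Mod_R\otimes\Sp_{T(n)}.
\]
The right-hand side is $\Mod_R(\Sp_{K(n)})$ by Theorem~\ref{thm:telescope}.

Finally, since $\Z$ is idempotent, every presentable $R$-linear $1$-semiadditive $\infty$-category is a $\C$-module. It inherits both the $\infty$-semiadditivity and the product decomposition of $\C$.
\end{proof}

The theorem applies in particular to every $1$-semiadditive tensor category with $\alpha_1=0$ in $\pi_*\one$, as such a category is $Q$-linear.

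\subsection{A Universal Property of $\Sp_{K(n)}$}

\begin{cor}\label{cor:universal}
The functor $\Z_n\to\Sp_{K(n)}$ is the Bousfield localization with respect to $Q$. Moreover, $\Tot\,\Mod_{Q^{\otimes\bullet+1}}(\Z)\simeq\prod_{n\ge0}\Sp_{K(n)}$.
\end{cor}

\begin{proof}
The functor $\Z_n\to\Sp_{T(n)}\to\Sp_{K(n)}$ is a composition of exact localizations, so it suffices to identify its kernel. Tensoring the equivalence of Theorem~\ref{thm:structure} with $\Z_n$ gives
\[
\Mod_Q(\Z_n)\simeq\Mod_Q(\Sp_{K(n)}).
\]
Let $\bar X\in\Sp_{K(n)}$ be the image of $X\in\Z_n$. Then $Q\otimes X=0$ if and only if $Q\otimes\bar X$ is $K(n)$-acyclic. Since $K(n)_*Q\ne0$, this holds if and only if $\bar X=0$.

For the second claim, apply Theorem~\ref{thm:structure} to the rings $Q^{\otimes\bullet+1}$ and use \eqref{eq:descent}.
\end{proof}

We end with the localizations of spectra. In \cite[Theorem B]{CSY}, the $1$-semiadditive localizations with respect to homotopy rings are shown to lie between $\Sp_{K(n)}$ and $\Sp_{T(n)}$. For an arbitrary $\otimes$-localization $L$ with $\Sp_L$ $1$-semiadditive, it is shown in \cite[Proposition 5.4.1]{CSY} that the support $\{n\mid LK(n)\ne0\}$ is either empty or a single finite height.

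\begin{cor}\label{cor:localizations}
Let $L$ be a $\otimes$-localization of spectra such that $\Sp_L$ is $1$-semiadditive, and let $M$ be a $Q$-module. If the support of $L$ is $\{n\}$, then $LM\simeq L_{K(n)}M$. If the support is empty, then $LM=0$.
\end{cor}

\begin{proof}
As $\Sp_L$ is a $\Z$-module, Theorem~\ref{thm:structure} gives
\[
\Mod_Q\otimes\Sp_L\simeq\prod_{k\ge0}\Mod_Q\otimes\Sp_{K(k)}\otimes\Sp_L.
\]
The $\infty$-category $\Sp_{K(k)}\otimes\Sp_L$ is the intersection $\Sp_{K(k)}\cap\Sp_L$. If $k$ is in the support, this is all of $\Sp_{K(k)}$ by \cite[Lemma 5.1.12]{CSY}. Otherwise it is zero, because $K(k)$ generates $\Sp_{K(k)}$ as a localizing subcategory \cite[Theorem 7.5]{HS}. So the $L$-local $Q$-modules are exactly the $K(n)$-local ones in the first case, and are all zero in the second.
\end{proof}

\end{document}
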